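# Spherical spreading from an arbitrary equilibrium for hyperbolic and parabolic gradient systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider gradient systems
$$\alpha u_{tt}+u_t=-\nabla V(u)+\Delta u,$$
where $\alpha\ge0$, the state variable is multidimensional, and the space dimension is at least two. The initial condition is a compactly supported perturbation, of any size, of a homogeneous equilibrium which may be stable, degenerate or unstable. It is proved that the leading edge of every such solution is asymptotically a round sphere expanding at a constant speed. This speed is characterized by the sign of the energy in travelling frames, and the invasion is either pulled or pushed. No symmetry, maximum principle or generic hypothesis is used.

## 1 Introduction

The object of this paper is the large time behaviour of solutions of
$$\alpha u_{tt}+u_t=-\nabla V(u)+\Delta u, \tag{1.1}$$
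where $x\in\mathbb R^n$ with $n\ge2$, $u(x,t)\in\mathbb R^d$, and $\alpha\ge0$. The system is parabolic if $\alpha=0$ and hyperbolic otherwise.

Such systems have a decreasing energy in every uniformly moving frame. This was exploited by Fife and McLeod [FM] and Muratov [Mu] for $\alpha=0$, and by Gallay and Joly [GJ] for $\alpha>0$. It led Risler [R1] to a complete description of bistable solutions on the line, for generic potentials. In higher dimension and for $\alpha=0$, he described radially symmetric solutions [R2], and general solutions when no invasion occurs [R3]. In all three papers the state at infinity is a nondegenerate minimum point of $V$.

The invasion of unstable states is the subject of a large literature [vS, AHS]. For parabolic gradient systems, pushed fronts were constructed in cylinders by Lucia, Muratov and Novaga [LMN]. Global convergence to such fronts on the line was proved by Oliver-Bonafoux and Risler [OR]. Pulled fronts on the line were shown by Avery and Scheel [AS] to attract open sets of steep data, under spectral hypotheses.

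These works leave aside the basic question in higher dimension: how does a localized disturbance without symmetry spread? For nonnegative solutions of scalar parabolic equations, Aronson and Weinberger [AW] proved by comparison that it spreads as a ball. Comparison is not available for (1.1). If $\alpha>0$, even the scalar equation fails to preserve positivity [HS]. Moreover, a system may have several fronts invading the same state at different speeds, and on the line the left and right speeds of a solution need not agree.

Theorem 1 below shows that in dimension $n\ge2$ a speed always exists and is the same in all directions. Nothing is assumed about the invaded equilibrium. Theorem 2 identifies this speed.

The proof studies the logarithm of the Laplace transform in space of the solution, by touching it from above with smooth functions. At a contact point the exponentially weighted solution is concentrated on a scale $\sqrt t$. It is then shown to move rigidly, in the direction of the weight, for a time much longer than $\sqrt t$. A non-spherical front would require a tangential drift, which is therefore excluded.

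The travelling frame energy is that of [GJ, R1], and the idea of defining a speed by its sign comes from [Mu, OR]. Touching logarithms by test functions is borrowed from viscosity solutions [ES], although no comparison principle is involved here.

## 2 Assumptions, notation, and statement of the results

### 2.1 Potential and localized solutions

Let us assume that

**(H)** $V:\mathbb R^d\to\mathbb R$ is smooth and bounded from below, and $D^2V$ and $D^3V$ are bounded.

A bounded solution for an arbitrary smooth potential fits into this setting, after truncating $V$ outside its range. If $\alpha=0$ and $V$ is coercive, all solutions are bounded [R3].

Let $m$ be any critical point of $V$. Up to changes of coordinates and an additive constant,
$$m=0,\qquad V(0)=0,\qquad D^2V(0)=-\operatorname{diag}(\lambda_1,\dots,\lambda_d),\qquad\lambda_1\ge\dots\ge\lambda_d.$$
The signs of the $\lambda_j$ are arbitrary.

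A *localized solution* is a solution of (1.1) whose initial data $u(\cdot,0)$, and $u_t(\cdot,0)$ if $\alpha>0$, are smooth and compactly supported. Under (H) it is global. Its distance to $m$ is measured by
$$h=|u|^2+|\nabla u|^2+\alpha|u_t|^2.$$

### 2.2 Speeds and travelling fronts

To a physical speed $\sigma\ge0$ with $\alpha\sigma^2<1$ let us associate
$$c=\frac{\sigma}{\sqrt{1-\alpha\sigma^2}},\qquad P(\sigma)=\frac{\sigma}{1-\alpha\sigma^2}.$$
The quantity $c$ is the *parabolic speed* of [R1]. The profiles of planar waves of speed $\sigma$ solve
$$\phi''+c\phi'=\nabla V(\phi). \tag{2.1}$$
A *pushed front* is a bounded nonconstant solution of (2.1) with $\int e^{cz}|\phi(z)|^2dz<\infty$. The *linear speed* $\sigma_{\rm lin}$ is the speed for which $c=2\sqrt{\max(\lambda_1,0)}$.

### 2.3 Energy in a travelling frame

For a velocity $v\in\mathbb R^n$ with $\alpha|v|^2<1$, let
$$\gamma^2=(1-\alpha|v|^2)^{-1},\qquad p=\gamma^2v,\qquad g(p)=p\cdot v.$$
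The map $v\mapsto p$ is a diffeomorphism onto $\mathbb R^n$, and $|p|=P(|v|)$. The function $g$ is the nonnegative root of $\alpha g^2+g=|p|^2$, and $\gamma^2=1+\alpha g$.

With $\rho=e^{p\cdot(x-vt)}$ and $w=u_t+v\cdot\nabla u$, let
$$E_v(t)=\int\rho\Big(\frac\alpha2|w|^2+\frac12|\nabla u|^2-\frac\alpha2|v\cdot\nabla u|^2+V(u)\Big)dx.$$

### 2.4 Main results

**Theorem 1 (spherical spreading).** *Assume (H) and $n\ge2$. For every localized solution there exists $\sigma\ge0$, with $\alpha\sigma^2<1$, such that the following conclusions hold.*

1. *For every $\varepsilon>0$, the quantity $\int_{|x|\ge(\sigma+\varepsilon)t}h\,dx$ goes to $0$ at an exponential rate as $t\to+\infty$.*
2. *If $\sigma>0$, there exists $\delta>0$ such that, for every $\varepsilon>0$, all large enough $T$ and all unit vectors $e$,*
$$\operatorname{ess\,sup}\big\{|u(x,t)|:\ |x-\sigma Te|+|t-T|\le\varepsilon T\big\}>\delta.$$
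3. *For $v\ne0$, the energy $E_v$ takes negative values if and only if $|v|<\sigma$.*

In particular, if $E_v(0)<0$ for a single velocity $v\neq0$, then the solution spreads faster than $|v|$ in every direction.

**Theorem 2 (nature of the speed).** *Let $\sigma$ be as in Theorem 1, and let $c$ be the corresponding parabolic speed.*

1. *If $\sigma>0$, then either $c=2\sqrt{\lambda_j}$ for some $j$ (pulled invasion), or the tail is steeper than critical (pushed invasion): there exists $p_1>P(\sigma)$ such that*
$$\int e^{p_1(|x|-\sigma t)}h\,dx\le e^{o(t)}.$$
2. *If $\sigma>\sigma_{\rm lin}$ and $u$ is bounded, there exists a pushed front of speed $\sigma$.*
3. *If $\sigma<\sigma_{\rm lin}$, then for every $\zeta\in\mathbb R^n$ with $|\zeta|\ge P(\sigma_{\rm lin})$ the initial condition satisfies*
$$\Big|\int e^{\zeta\cdot x}\big((1+\alpha\nu)u^1+\alpha u^1_t\big)(x,0)\,dx\Big|\le C_\zeta\int e^{\zeta\cdot x}h(x,0)\,dx. \tag{2.2}$$
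*Here $u^1$ is the first component of $u$, $\nu$ is the positive root of $\alpha\nu^2+\nu=|\zeta|^2+\lambda_1$, and $C_\zeta$ does not depend on the solution.*

The left-hand side of (2.2) is linear in the data and the right-hand side is quadratic. So (2.2) fails for all small nonzero multiples of any datum for which the left-hand side does not vanish.

It also fails after an arbitrarily small perturbation of any datum. Indeed, add to $u^1(\cdot,0)$ a nonnegative bump of size $e^{-3|\zeta|R/4}$ centred at $R\zeta/|\zeta|$, with $R$ large. Thus $\sigma\ge\sigma_{\rm lin}$ on a set of data which is open and dense for the $H^1\times L^2$ topology, when perturbations are small with the weight $e^{\zeta\cdot x}$ as well.

**Corollary 3 (linear determinacy).** *Assume that $\lambda_1>0$ and that $V(u)\ge-\lambda_1|u|^2/2$ for all $u$. Then every localized solution violating (2.2) for some admissible $\zeta$ spreads in all directions at exactly the speed*
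$$\sigma_{\rm lin}=\frac{2\sqrt{\lambda_1}}{\sqrt{1+4\alpha\lambda_1}}.$$

This applies, for instance, to sign-changing solutions of the damped sine-Gordon equation, in every dimension and for every damping.

### 2.5 Additional questions

The results concern the leading edge, up to errors $o(t)$. They do not describe the interior of the ball, and they do not assert convergence to a front profile. Two further questions remain open here.

- If $0<\sigma\le\sigma_{\rm lin}$ and the invasion is not pulled, is $\sigma$ the speed of a planar pushed front?
- If all $\lambda_j$ are positive, is $\sigma$ positive for every nonzero datum?

### 2.6 Organization of the paper

Section 3 contains the energy identities. The main step is Proposition 4.2, "contact implies transport", proved in Section 4. Isotropy is derived from it in Section 5. Theorems 1 and 2 are proved in Sections 6 and 7. An inequality of Hardy type, used once in Section 4, is proved in Section 8.

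## 3 Preliminaries

Let $N(u)=D^2V(0)u-\nabla V(u)$, so that $|N(u)|\le C\min(|u|,|u|^2)$.

Since $\nabla V$ is globally Lipschitz, linear theory gives $u(\cdot,t)\in H^2$ and $u_t(\cdot,t)\in L^2$, and also $u_t(\cdot,t)\in H^1$ if $\alpha>0$. This holds with every exponential weight, locally uniformly in time, and justifies the computations below. The usual energy estimate gives, locally uniformly in $p$,
$$\frac d{dt}\int e^{p\cdot x}h\,dx\le C\int e^{p\cdot x}h\,dx. \tag{3.1}$$

### 3.1 Energy and momentum in a travelling frame

Let $\ell=\frac12|\nabla u|^2-\frac\alpha2|u_t|^2+V(u)$. Multiplying (1.1) by $\partial_ju$ gives
$$\alpha\partial_t(u_t\cdot\partial_ju)+u_t\cdot\partial_ju=\sum_i\partial_i(\partial_iu\cdot\partial_ju)-\partial_j\ell.$$
Hence, for every affine vector field $X$ evaluated at $x-vt$,
$$\begin{aligned}\frac d{dt}\,\alpha\!\int\rho\,u_t\cdot(X\cdot\nabla u)={}&-\gamma^2\!\int\rho\,w\cdot(X\cdot\nabla u)+\int\rho\,(p\cdot X+\operatorname{div}X)\,\ell\\&-\sum_{i,j}\int\rho\,\partial_iX_j\,(\partial_iu+\alpha v_iu_t)\cdot\partial_ju.\end{aligned} \tag{3.2}$$
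Adding (3.2) with $X=v$ to the identity obtained by multiplying (1.1) by $\rho u_t$ yields
$$E_v'=-\gamma^2\int\rho|w|^2. \tag{3.3}$$
Observe also that
$$E_v=\int\rho\,\ell+\alpha\int\rho\,u_t\cdot w. \tag{3.4}$$

Finally, the Poincaré inequality $\int\rho|p\cdot\nabla u|^2\ge\frac14|p|^4\int\rho|u|^2$ gives
$$E_v\ge\int\rho\Big(\frac{g(p)}8|u|^2+V(u)\Big). \tag{3.5}$$

### 3.2 Growth rate

Let
$$F(p,t)=\log\int e^{p\cdot x}h(x,t)\,dx,\qquad f(p)=\max\Big(0,\ \limsup_{t\to+\infty}\frac{F(p,t)}t\Big).$$
The function $F(\cdot,t)$ is convex. By (3.1), $f$ is finite and convex. Covering by small simplices, convexity also gives, for every compact set $K$,
$$\limsup_{t\to+\infty}\ \sup_{p\in K}\Big(\frac{F(p,t)}t-f(p)\Big)\le0. \tag{3.6}$$

**Lemma 3.1 (sign of the energy and growth rate).**

1. *If $E_v(t)\ge0$ for all $t$, then*
$$e^{F(p,t)}\le C(1+t)\,e^{g(p)t}\,e^{F(p,0)},$$
*with $C$ independent of the solution. This is the case whenever $|p|$ is large enough.*
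2. *Otherwise, $\liminf F(p,t)/t\ge g(p)$.*
3. *$\int h\,dx\le C(1+t)^{n+1}$. In particular $f(0)=0$.*

*Proof.* Let $H=\int\rho h$ and $M=\int\rho|u|^2$. Then
$$|E_v|\le CH,\qquad H\le C(E_v+CM),\qquad|(\sqrt M)'|^2\le\int\rho|w|^2.$$

If $E_v\ge0$, then (3.3) bounds $\int_0^\infty\!\int\rho|w|^2$ by $CH(0)$. So $M(t)$, and then $H(t)$, are at most $C(1+t)H(0)$. By (3.5), $E_v\ge0$ for large $|p|$. This proves conclusion 1.

If $E_v(t_0)<0$, then $CH(t)\ge|E_v(t_0)|$ for $t\ge t_0$. This proves conclusion 2.

Applying conclusion 1 to large multiples of the vectors $\pm e_i$ gives $\int_{|x|\ge Ct}h\le C$. Since $V\ge-C\min(1,|u|^2)$, it follows that $\int V(u)\ge-C(1+t)^n$. By (3.3) with $v=0$, $\int_0^t\!\int|u_t|^2\le C(1+t)^n$. This bounds $\int|u|^2$ by $C(1+t)^{n+1}$, and the bound $E_0(t)\le E_0(0)$ does the same for $\int h$. ∎

## 4 Contact implies transport

### 4.1 Definitions and hypotheses

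**Definition 4.1 (contact sequence).** A *contact sequence* consists of

- times $t_k\to+\infty$, and durations $S_k\le t_k^{2/3}$ with $\sqrt{t_k}=o(S_k)$,
- points $x_k$ and real numbers $\Phi_k$,
- convergent sequences $p_k\to p\ne0$, $r_k\to r$ and $\xi_k\to\xi$, with $1+\alpha r>\sqrt\alpha\,|p|$,

with the following property. Let
$$\varphi_k(x,s)=\tfrac12(p_k\cdot x-r_ks-\Phi_k),\qquad d\mu_{k,s}=e^{2\varphi_k(x,s)}h(x,t_k+s)\,dx.$$
Then $\inf_k\mu_{k,0}(\mathbb R^n)>0$ and, for every $K>0$,
$$\sup_k\ \sup_{|s|\le S_k}\int\exp\Big(\frac{K|x-x_k-\xi_ks|}{\sqrt{t_k}}\Big)d\mu_{k,s}<\infty. \tag{4.1}$$

Thus the weighted solution stays concentrated around a point moving at velocity $\xi_k$. The durations $S_k$ may be decreased at will, provided that $\sqrt{t_k}=o(S_k)$. Let us introduce
$$I(p,r)=r+\frac\alpha2r^2-\frac12|p|^2.$$

### 4.2 Statement

**Proposition 4.2 (contact implies transport).** *For a contact sequence, the equality*
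$$\xi=\frac p{1+\alpha r}$$
*holds in each of the following cases.*

- **(a)** *$\varphi_k(x_k,0)/\sqrt{t_k}\to+\infty$. In this case, moreover, $I(p,r)=2\lambda_j$ for some $j$.*
- **(b)** *$|u(x,t_k+s)|\le\delta$ for $|x-x_k|\le t_k^{3/4}$ and $|s|\le S_k$. Here $\delta>0$ depends only on $V$, $\alpha$, $n$, $|p|$ and $r$.*
- **(c)** *$r_k-g(p_k)=O(t_k^{-1/2})$ and $\xi\cdot p=r$.*

In case (a) the weighted mass lies far ahead of the region where the nonlinearity matters. In case (b) the solution is small, though not exponentially so. Case (c) is fully nonlinear, and it is there that the gradient structure is used.

### 4.3 Set-up for the proof

Constants $C$ do not depend on $k$, and the index $k$ is omitted from $S$, $\varphi$ and the objects defined below. The norms of $L^2(\mathbb R^n)$ and $L^2(\mathbb R^{n+1})$ are denoted by $\|\cdot\|$ and $\|\cdot\|_*$. Let
$$\Gamma=1+\alpha r_k,\qquad v_k=p_k/\Gamma,\qquad D=\partial_s+v_k\cdot\nabla,$$
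$$A=\mathrm{Id}-\alpha v_k\otimes v_k,\qquad\beta_j=\lambda_j-\tfrac12I(p_k,r_k).$$
The matrix $A$ is uniformly positive definite for large $k$.

The function $y(x,s)=e^{\varphi}u(x,t_k+s)$ satisfies
$$Ly=e^\varphi N(u),\qquad L=\alpha D^2-2\alpha(v_k\cdot\nabla)D+\Gamma D-\operatorname{div}(A\nabla)-\operatorname{diag}(\beta_j). \tag{4.2}$$
The density of $\mu_{k,s}$ is comparable to $|y|^2+|\nabla y|^2+\alpha|y_s|^2$.

Let $Q_j(\eta)=A\eta\cdot\eta-\beta_j$. Let $\mathfrak m$ be the Fourier multiplier in $x$ acting on the $j$th component by $\min(1,|Q_j(\eta)|)$. If $i\omega$ is the symbol of $D$, the symbol of $L$ on this component is
$$-\alpha\omega^2+2\alpha(v_k\cdot\eta)\omega+i\Gamma\omega+Q_j(\eta).$$
Its modulus is at least $\Gamma|\omega|$. Where its modulus is at most $1$, both $\omega$ and $\eta$ are bounded, so the modulus also controls $|Q_j|$. Consequently, for $Z$ and $LZ$ in $L^2(\mathbb R^{n+1})$,
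$$\|DZ\|_*+\|\mathfrak mZ\|_*\le C\|LZ\|_*. \tag{4.3}$$

Fix a smooth function $\theta:\mathbb R\to[0,1]$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Given $R\in[S,+\infty]$, let
$$\chi=\theta\big(|x-x_k-\xi_ks|/R\big),\qquad Y=\chi y,\qquad Z=\theta(s/S)\,Y.$$
The derivatives of the cut-offs are $O(1/S)$, so (4.1) gives
$$\|LZ\|_*\le\|\theta(s/S)\,\chi e^\varphi N(u)\|_*+CS^{-1/2}. \tag{4.4}$$

### 4.4 Small dissipation implies transport

**Lemma 4.3 (rigid transport).** *Assume that, for some choice of $R$,*
$$\int_{|s|\le S/2}\|DY\|^2ds\le C/S. \tag{4.5}$$
*Then $\|Y(s)\|\ge1/C$ for $|s|\le S/C$, and $\xi_k-v_k\to0$.*

*Proof.* By (3.1), $\mu_{k,s}(\mathbb R^n)\ge1/C$ for $s\in[-1,0]$. Let us multiply (4.2) by $y$ times a cut-off in time, and use
$$|\nabla y|^2-\alpha|y_s|^2\ge C^{-1}|\nabla y|^2-C\alpha|Dy|^2.$$
This gives
$$\frac1C\le\int_{-1}^0\mu_{k,s}(\mathbb R^n)\,ds\le C\int_{-2}^2\big(\|y\|^2+\alpha\|Dy\|^2\big)ds.$$
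By (4.1), replacing $y$ by $Y$ on the right changes the integral by $o(1)$. With (4.5), it follows that $\int_{-2}^2\|Y\|^2\ge1/C$.

Next, (4.5) implies
$$\|Y(\cdot+v_ks,s)-Y(\cdot,0)\|\le C\sqrt{|s|/S}\qquad\text{for }|s|\le S/2. \tag{4.6}$$
This proves the lower bound.

By (4.1), there is $K_0$ such that more than three quarters of $\|Y(s)\|^2$ lies within distance $K_0\sqrt{t_k}$ of $x_k+\xi_ks$, for $|s|\le S/C$. Take $s=K\sqrt{t_k}$ with $K$ arbitrary. The right-hand side of (4.6) goes to $0$. So for large $k$ the balls of radius $K_0\sqrt{t_k}$ centred at $x_k$ and at $x_k+(\xi_k-v_k)s$ intersect. Thus $\limsup|\xi_k-v_k|\le2K_0/K$ for every $K$. ∎

It remains to prove (4.5) in each case.

### 4.5 Case (a): far ahead of the front

Decrease $S$ so that $S=o(\varphi(x_k,0))$, and take $R=S$. Then $\varphi\ge\sqrt{t_k}$ on the support of $Z$. There,
$$|e^\varphi N(u)|\le Ce^{-\varphi/n}|y|^{1+1/n}.$$
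By Sobolev's inequality, the first term on the right of (4.4) is exponentially small in $\sqrt{t_k}$. Hence $\|LZ\|_*^2\le C/S$, and (4.3) gives (4.5).

Inequality (4.3) also gives $\|\mathfrak mZ\|_*^2\le C/S$. So at some time $s$,
$$\|Y\|\ge1/C,\qquad\|\mathfrak mY\|\le C/S,\qquad\|(x-x_k-\xi_ks)Y\|\le C\sqrt{t_k}.$$

Assume by contradiction that no $\beta_j$ goes to $0$. We use a commutator argument in the spirit of Mourre [Mo]. For each $j$ there is a smooth compactly supported vector field $B$, bounded in $C^1$ uniformly in $k$, with
$$|1-B\cdot\nabla Q_j|\le C\min(1,|Q_j|).$$
Indeed, take $B=0$ if $\beta_j<0$, and take a truncation of $\eta/(2\beta_j)$ if $\beta_j>0$.

After translating the centre $x_k+\xi_ks$ to the origin, integrate $B\cdot\nabla Q_j\,|\widehat{Y^j}|^2$ by parts. Summing over $j$ gives
$$\|Y\|^2\le C\|\mathfrak mY\|\big(\|Y\|+\|xY\|\big)\le C\sqrt{t_k}/S\to0,$$
a contradiction. Thus $I(p,r)=2\lambda_j$ for some $j$.

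### 4.6 Case (b): small amplitude

Take $R=t_k^{3/4}/2$. For $|s|\le S$ we have $|Y|\le\delta e^\varphi$, and
$$|\chi e^\varphi N(u)|\le Ce^{-\varphi}|Y|^2+C\,\mathbf 1_{\{\chi<1\}}|y|.$$
By (4.1), the last term has norm $O(e^{-t_k^{1/4}})$.

Lemma 8.1, applied to each component with the $z$ axis along $p_k$, gives
$$\|e^{-\varphi}|Y|^2\|\le C_1\delta\|\mathfrak mY\|.$$
By (4.4) and (4.3),
$$\|LZ\|_*\le C_2\delta\|LZ\|_*+CS^{-1/2},$$
where $C_2$ depends only on $V$, $\alpha$, $n$, $|p|$ and $r$. For $\delta=1/(2C_2)$ this yields $\|LZ\|_*^2\le C/S$, hence (4.5).

### 4.7 Case (c): at the front

We have $r=g(p)>0$. Since $g(p)/|p|$ has a positive radial derivative, the radial derivative of $g$ at $p$ exceeds $r/|p|=\xi\cdot p/|p|$. Hence there are vectors $a_k=O(t_k^{-1/2})$, parallel to $p_k$, such that
$$g(p_k+a_k)=r_k+a_k\cdot\xi_k.$$
Replace $(p_k,r_k,\Phi_k)$ by $(p_k+a_k,\ r_k+a_k\cdot\xi_k,\ \Phi_k+a_k\cdot x_k)$. This multiplies $\mu_{k,s}$ by $e^{a_k\cdot(x-x_k-\xi_ks)}$. By (4.1), the result is still a contact sequence, with the same limits.

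So we may assume $r_k=g(p_k)$. Then $v_k$ is the velocity associated with $p_k$ in Section 2.3. The weight $e^{2\varphi}$ is a constant multiple of $\rho$, and $Dy=e^\varphi w$.

Take $R=+\infty$, and let $E(s)$ denote the energy $E_{v_k}$ computed with the weight $e^{2\varphi}$. The function
$$J(s)=\frac\alpha{r_k}\int e^{2\varphi}u_t\cdot(v_k\cdot\nabla u)$$
is bounded. By (3.2) with $X=v_k$, and by (3.4),
$$\int e^{2\varphi}\ell=J'+O(\|Dy\|),\qquad E=J'+O(\|Dy\|). \tag{4.7}$$

Let $\vartheta(s)=\theta(s/S)$. By (3.3) and (4.7), integrating the term $J'$ by parts,
$$\Gamma\int\vartheta^2\|Dy\|^2ds=\int(\vartheta^2)'E\,ds\le\frac CS+\frac C{\sqrt S}\Big(\int\vartheta^2\|Dy\|^2ds\Big)^{1/2}.$$
Therefore
$$\int\vartheta^2\|Dy\|^2ds\le C/S, \tag{4.8}$$
which implies (4.5). Proposition 4.2 is proved. ∎

## 5 Isotropy of the growth rate

### 5.1 Construction of contact sequences

**Lemma 5.1 (touching from above).** *Let $p_0\ne0$ satisfy $1+\alpha f(p_0)>\sqrt\alpha|p_0|$, and let $T_k\to+\infty$ satisfy $F(p_0,T_k)/T_k\to f(p_0)$. Let $\mathcal Q$ be the product of a small closed ball centred at $p_0$ with $[\frac12,\frac32]$. Let $\Psi_\kappa(p,\tau)$ be smooth in $(\kappa,p,\tau)$ and such that, for small $\kappa\ge0$ and on $\mathcal Q$,*
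$$\Psi_0=\tau\psi(p),\qquad\Psi_\kappa(p_0,1)=f(p_0),$$
$$\Psi_\kappa-\tau f(p)\ge C^{-1}\big(|p-p_0|^2+\kappa(\tau-1)^2\big).$$
*Then there are $\kappa_k\to0$, $b_k\to0$ and $(p_k,\tau_k)\to(p_0,1)$ with the following property. Let $\Theta_k=\Psi_{\kappa_k}+b_k|p|$, and evaluate it and its derivatives at $(p_k,\tau_k)$. Then*
$$t_k=\tau_kT_k,\quad\Phi_k=T_k\Theta_k,\quad x_k=T_k\nabla_p\Theta_k,\quad r_k=\partial_\tau\Theta_k,\quad\xi_k=\partial_\tau\nabla_p\Theta_k$$
*define a contact sequence, with limits $p_0$, $r=f(p_0)$ and $\xi=\nabla\psi(p_0)$.*

*Proof.* By (3.6), there are $\varepsilon_k\to0$ such that
$$F(p,\tau T_k)/T_k\le\tau f(p)+\varepsilon_k\ \text{ on }\mathcal Q,\qquad F(p_0,T_k)/T_k\ge f(p_0)-\varepsilon_k.$$
Let $\kappa_k=\max(\sqrt{\varepsilon_k},T_k^{-1/4})$. Let $b_k$ be the maximum over $\mathcal Q$ of
$$\big(F(p,\tau T_k)/T_k-\Psi_{\kappa_k}(p,\tau)\big)/|p|,$$
and let $(p_k,\tau_k)$ be a point where it is reached. Then $|b_k|\le C\varepsilon_k$ and
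$$|p_k-p_0|^2+\kappa_k(\tau_k-1)^2\le C\varepsilon_k.$$
So $(p_k,\tau_k)\to(p_0,1)$.

We have $F(p,\tau T_k)\le T_k\Theta_k(p,\tau)$ on $\mathcal Q$, with equality at $(p_k,\tau_k)$. Let $S_k=\sqrt{T_k/\kappa_k}$, so that $S_k\le T_k^{5/8}$. Since $|\partial_\tau^2\Theta_k|\le C\kappa_k$, Taylor's formula gives, for $|a|\le K/\sqrt{t_k}$ and $|s|\le S_k$,
$$F(p_k+a,t_k+s)\le\Phi_k+r_ks+a\cdot(x_k+\xi_ks)+C_K.$$
Taking $a$ along the coordinate axes yields (4.1). The equality at $(p_k,\tau_k)$ means that $\mu_{k,0}(\mathbb R^n)=1$. ∎

### 5.2 Growth rate along rays

We use Alexandrov's theorem: a finite convex function has a second order Taylor expansion at almost every point [EG, §6.4]. Let us write $I(p)$ for $I(p,f(p))$.

**Lemma 5.2 (alternative for the growth rate).** *For almost every $p$ such that $f(p)>0$ and $1+\alpha f(p)>\sqrt\alpha|p|$, one of the following holds:*

- *(i) $p\cdot\nabla f=f$;*
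- *(ii) $\nabla f=p/(1+\alpha f)$ and $I(p)\in\{2\lambda_1,\dots,2\lambda_d\}$.*

*Proof.* Let $p_0$ be such a point, at which $f$ has a second order expansion. Since $f$ is convex and $f(0)=0$, we have $p_0\cdot\nabla f(p_0)\ge f(p_0)$. Assume that this inequality is strict.

Apply Lemma 5.1 along a sequence realizing the upper limit, with
$$\Psi_\kappa=\tau\big(f(p_0)+\nabla f(p_0)\cdot(p-p_0)+K|p-p_0|^2\big)+\kappa(\tau-1)^2$$
and $K$ large. Then $2\varphi_k(x_k,0)/T_k\to p_0\cdot\nabla f(p_0)-f(p_0)>0$. Case (a) of Proposition 4.2 gives (ii). ∎

For a unit vector $e$, let
$$\sigma(e)=\lim_{\varrho\to0^+}f(\varrho e)/\varrho\ \ge0.$$
The function $p\mapsto|p|\,\sigma(p/|p|)$ is the directional derivative of $f$ at $0$. It is convex. So $\sigma(\cdot)$ is Lipschitz, and it has a second order expansion at almost every point of the sphere.

**Lemma 5.3 (profile along a ray).** *For every unit vector $e$, we have $\alpha\sigma(e)^2<1$. Let $P_e=P(\sigma(e))$ and let $c(e)$ be the parabolic speed corresponding to $\sigma(e)$. Then*
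$$f(\varrho e)=\varrho\,\sigma(e)\qquad\text{for }0\le\varrho\le P_e, \tag{5.1}$$
$$f(\varrho e)\le g(\varrho e)\quad\text{and}\quad I(\varrho e)\le\tfrac12c(e)^2\qquad\text{for }\varrho\ge P_e, \tag{5.2}$$
$$f(\varrho e)\le\varrho\,\sigma(e)+\tfrac12(\varrho-P_e)^2\qquad\text{for all }\varrho\ge0. \tag{5.3}$$

*Proof.* The open set $\mathcal P=\{f>g\}$ is bounded, by Lemma 3.1. Lemma 5.2 applies on $\mathcal P$, because $(1+\alpha g)^2=1+\alpha g+\alpha|p|^2$. There, alternative (ii) would give
$$p\cdot\nabla f\le|p|^2/(1+\alpha g)=g<f,$$
which is impossible. So $f/|p|$ is locally constant along rays in $\mathcal P$.

On the other hand, $g(\varrho e)/\varrho=P^{-1}(\varrho)$ increases strictly from $0$. A component of the intersection of $\mathcal P$ with the ray must therefore start at $\varrho=0$, and it ends where $P^{-1}(\varrho)=\sigma(e)$. Such a component exists exactly when $\sigma(e)>0$. This proves $\alpha\sigma(e)^2<1$, equality (5.1), and the first inequality of (5.2).

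At $\varrho=P_e$ we have $I=g/2=c(e)^2/2$. Consider the open set where $\varrho>P_e$ and $I>0$. There $f>0$ and $(1+\alpha f)^2=1+\alpha|p|^2+2\alpha I$, so Lemma 5.2 applies. The quantity
$$p\cdot\nabla I=(1+\alpha f)\,p\cdot\nabla f-|p|^2$$
vanishes under alternative (ii). It is nonpositive under alternative (i), since $f\le g$. Thus $\max(I,0)$ is nonincreasing along rays beyond $P_e$, and (5.2) follows.

Finally, $f(\varrho e)\ge\varrho\sigma(e)$ and $\partial_rI\ge1$ for $r\ge0$, while
$$I\big(\varrho e,\varrho\sigma(e)\big)=\tfrac12c(e)^2-\tfrac12\big(1-\alpha\sigma(e)^2\big)(\varrho-P_e)^2.$$
Together with (5.1) and (5.2), this gives (5.3). ∎

### 5.3 Contact at the front

**Lemma 5.4 (critical contact sequences).** *Let $e_0$ be a direction at which $\sigma(\cdot)$ is positive and has a second order expansion. Then there is a contact sequence with limits*
$$p_0=P_{e_0}e_0,\qquad r=g(p_0),\qquad\xi=\sigma(e_0)e_0+\nabla\sigma(e_0),$$
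*which satisfies (a) or (c). Here $\nabla\sigma$ is the gradient on the sphere.*

*Proof.* Choose a smooth function $\tilde\sigma$ near $e_0$ with
$$|e-e_0|^2\le\tilde\sigma(e)-\sigma(e)\le C|e-e_0|^2.$$
For $p=|p|e$, let
$$\sigma_\kappa=\tilde\sigma(e)+2\kappa(\tau-1),\qquad\Delta_\kappa=|p|-P(\sigma_\kappa),$$
$$\Psi_\kappa=|p|\big(\tau\tilde\sigma(e)+\kappa(\tau-1)^2\big)+4\tau\Delta_\kappa^2.$$
By (5.3),
$$f(p)\le|p|\sigma(e)+\Delta_0^2+C|e-e_0|^4.$$
Moreover $\Delta_\kappa^2\ge\frac12\Delta_0^2-C\kappa^2(\tau-1)^2$, and $\Delta_0^2+|e-e_0|^2$ is comparable to $|p-p_0|^2$. So the hypotheses of Lemma 5.1 hold, along a sequence realizing the upper limit at $p_0$. The resulting contact sequence has the stated limits, and $\xi\cdot p_0=r$.

Let $d_k$ be the value of $\Delta_{\kappa_k}$ at the contact point; it goes to $0$. Both $r_k$ and $g(p_k)$ are equal to $|p_k|\sigma_{\kappa_k}+O(|d_k|)$. Hence
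$$r_k-g(p_k)=O(|d_k|). \tag{5.4}$$
The terms of $\Theta_k$ that are homogeneous of degree one in $p$ do not contribute to $p\cdot\nabla_p\Theta_k-\Theta_k$. Hence
$$2\varphi_k(x_k,0)=4t_k\big(2|p_k|d_k-d_k^2\big)=\big(8|p_0|+o(1)\big)\,t_kd_k. \tag{5.5}$$

A fixed part of the mass of $\mu_{k,0}$ lies within distance $C\sqrt{t_k}$ of $x_k$, and $\int h$ is polynomially bounded by Lemma 3.1. Therefore $\varphi_k(x_k,0)\ge-C\sqrt{t_k}$.

By (5.5), up to extracting a subsequence, either $d_k\sqrt{t_k}\to+\infty$ or $d_k\sqrt{t_k}$ is bounded. The first case is (a). By (5.4), the second case is (c). ∎

**Proposition 5.5 (isotropy).** *The function $\sigma(\cdot)$ is constant.*

*Proof.* Otherwise, since it is Lipschitz and nonnegative on a connected sphere, there is a direction $e_0$ as in Lemma 5.4 with $\nabla\sigma(e_0)\ne0$. By Proposition 4.2, the vector $\xi=\sigma(e_0)e_0+\nabla\sigma(e_0)$ is parallel to $e_0$. This is a contradiction, since $\nabla\sigma(e_0)$ is orthogonal to $e_0$. ∎

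From now on, $\sigma$ denotes this constant and $c$ the corresponding parabolic speed.

## 6 Proof of Theorem 1

### 6.1 Decay outside the ball

Choose $\sigma'\in(\sigma,\sigma+\varepsilon/2)$ with $\alpha\sigma'^2<1$. By (5.2), $f(p)\le\sigma'|p|$ for $|p|=P(\sigma')$. So the integral of $h$ over each half-space $\{x\cdot e\ge(\sigma+3\varepsilon/4)t\}$ decays exponentially. Finitely many such half-spaces cover $\{|x|\ge(\sigma+\varepsilon)t\}$. This proves conclusion 1.

### 6.2 Sign of the energy

If $0<|v|<\sigma$, then $f(p)>g(p)$ by (5.1). By Lemma 3.1, $E_v$ takes negative values.

Conversely, the set of velocities for which $E_v$ takes negative values is open. If it contained a velocity with $|v|\ge\sigma$, it would contain one with $|v|>\sigma$. For the latter, Lemma 3.1 gives $f(p)\ge g(p)$. Then $I(p)\ge g(p)/2>c^2/2$, contradicting (5.2). This proves conclusion 3.

### 6.3 Invasion in every direction

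Assume $\sigma>0$. We first show that the upper limit defining $f$ is a limit:
$$F(\varrho e,t)/t\to\sigma\varrho\qquad\text{for }0<\varrho<P(\sigma). \tag{6.1}$$
Let $\varrho_-=P(\sigma)-\epsilon^2$ and $\varrho_+=P(\sigma)+\epsilon$, with $\epsilon>0$ small. By conclusion 3 and Lemma 3.1,
$$\liminf F(\varrho_-e,t)/t\ge g(\varrho_-e)\ge\sigma\varrho_--C\epsilon^2.$$
By (5.3),
$$\limsup F(\varrho_+e,t)/t\le\sigma\varrho_++\epsilon^2/2.$$
The point $\varrho_-$ is a convex combination of $\varrho$ and $\varrho_+$, in which $\varrho$ has weight at least $\epsilon/C$. Convexity of $F$ gives $\liminf F(\varrho e,t)/t\ge\sigma\varrho-C\epsilon$. With (5.1), this proves (6.1).

Let $\delta$ be given by case (b) of Proposition 4.2, for $|p|=P(\sigma)/2$ and $r=\sigma|p|$. Assume that conclusion 2 fails for this $\delta$. Then there are $\varepsilon>0$, $T_k\to+\infty$ and $e_k\to e$ such that $|u|\le\delta$ on
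$$\{|x-\sigma T_ke_k|+|t-T_k|\le\varepsilon T_k\}.$$

By (6.1), Lemma 5.1 applies along this very sequence $T_k$, with $p_0=P(\sigma)e/2$ and
$$\Psi_\kappa=\tau\big(\sigma|p|+|p-p_0|^2\big)+\kappa(\tau-1)^2.$$
It provides a contact sequence with $t_k/T_k\to1$, $x_k/T_k\to\sigma e$ and $\xi=\sigma e$. This sequence satisfies (b) for large $k$. Therefore
$$\sigma=\frac{|p_0|}{1+\alpha\sigma|p_0|},$$
that is, $|p_0|=P(\sigma)$. This is a contradiction. Theorem 1 is proved. ∎

## 7 Proof of Theorem 2 and Corollary 3

### 7.1 Pulled or pushed

On the sphere $|p|=P(\sigma)$ we have $I(p)=c^2/2$. If $c^2\ne4\lambda_j$ for every $j$, then by continuity alternative (ii) of Lemma 5.2 is excluded near this sphere. So $f(p)=\sigma|p|$ on a larger ball.

For every $\epsilon>0$, the function $e^{p_1|x|}$ is bounded by a finite sum of functions $e^{p\cdot x}$ with $|p|=p_1+\epsilon$. Taking $p_1$ slightly larger than $P(\sigma)$ proves conclusion 1.

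### 7.2 Existence of a pushed front

Assume that $\sigma>\sigma_{\rm lin}$ and that $u$ is bounded. Take the contact sequence given by Lemma 5.4 in any direction. Since $\beta_j\to\lambda_j-c^2/4<0$ for every $j$, case (a) is excluded. So we are in the setting of Section 4.7. Since $\xi_k-v_k\to0$, we may decrease $S$ so that $|\xi_k-v_k|S\le\sqrt{t_k}$. We may also take $S$ to be an even integer.

**Transverse derivatives.** Let $(z,x')$ be the coordinates of $x-x_k-v_ks$, with $z$ along $p_k$. Apply (3.2) with $X=(q\cdot x')q$, where $q$ is a unit vector orthogonal to $p_k$. Multiply by $\vartheta^2$ and integrate in time.

By (4.1), $\int|X|^2d\mu_{k,s}\le Ct_k$. By (4.7) and (4.8), the term containing $\ell$ is bounded and the other two error terms are $O(\sqrt{t_k})$. Hence
$$\int_{|s|\le S/2}\big(\|Dy\|^2+\|\nabla_{x'}y\|^2\big)ds\le C\sqrt{t_k}. \tag{7.1}$$

**The nonlinearity is not negligible.** Since all the limits of the $\beta_j$ are negative, $\mathfrak m$ is bounded from below. Apply (4.3) to $\theta(2s/S)\,y$, whose squared norm is at least $S/C$ by Lemma 4.3. This gives
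$$\int_{|s|\le S/2}\int|u|^2|y|^2\ge S/C. \tag{7.2}$$

**Choice of a column.** Cut the slab $|s|\le S/2$ into columns, each the product of a unit cube in $(s,x')$ with the $z$ axis. By (4.1), (7.1) and (7.2), one column $\mathcal C$ satisfies
$$C\int_{\mathcal C}|u|^2|y|^2>\int_{\mathcal C}\big(|y|^2+|\nabla y|^2\big)+\frac S{\sqrt{t_k}}\int_{\mathcal C}\big(|Dy|^2+|\nabla_{x'}y|^2\big).$$
This inequality is unchanged if $y$ is multiplied by a constant. After a translation in $z$, we may therefore assume that $y=e^{|p_k|z/2}u$ and $\int_{\mathcal C}|y|^2=1$.

Since $u$ is bounded, $y$ is bounded in $H^1(\mathcal C)$, and $Dy$ and $\nabla_{x'}y$ go to $0$ in $L^2(\mathcal C)$. Moreover $\int_{\mathcal C}|u|^2|y|^2\ge1/C$.

**Passage to the limit.** The region $z<-K$ contributes at most $Ce^{-|p_k|K}$ to this last integral. In the region $z>K$,
$$|u|^2|y|^2\le Ce^{-|p_k|K/n}|y|^{2+2/n},$$
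so by Sobolev's inequality its contribution is also uniformly small for large $K$.

Hence a subsequence of these translates of $u$ converges in $L^2_{\rm loc}$ to a nonzero bounded function $U(z)$, with $\int e^{P(\sigma)z}|U|^2dz<\infty$. Passing to the limit in (1.1) gives
$$(1-\alpha\sigma^2)U''+\sigma U'=\nabla V(U).$$
The function $\phi(z)=U(\sqrt{1-\alpha\sigma^2}\,z)$ is a pushed front of speed $\sigma$. This proves conclusion 2.

### 7.3 Speeds below the linear speed

Assume $\sigma<\sigma_{\rm lin}$, so that $c^2<4\lambda_1$. Let $\zeta$ and $\nu$ be as in the statement, and let
$$b(t)=\int e^{\zeta\cdot x}\big((1+\alpha\nu)u^1+\alpha u^1_t\big)dx.$$
By (1.1),
$$b'=\nu b+\int e^{\zeta\cdot x}N^1(u)\,dx.$$

By (5.2), $I(2\zeta)<2\lambda_1$, which means that $f(2\zeta)<2\nu$. By the Cauchy–Schwarz inequality,
$$|b(t)|^2\le C_\epsilon\int e^{2\zeta\cdot x+\epsilon|x|}h\,dx.$$
Since $f$ is continuous, taking $\epsilon$ small gives $b(t)=o(e^{\nu t})$. Consequently
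$$b(0)=-\int_0^\infty e^{-\nu t}\int e^{\zeta\cdot x}N^1(u)\,dx\,dt.$$

The velocity associated with $\zeta$ has norm greater than $\sigma$, so the corresponding energy stays nonnegative by Theorem 1. By Lemma 3.1 and $|N(u)|\le C|u|^2$, the inner integral is bounded by
$$C(1+t)\,e^{g(\zeta)t}\int e^{\zeta\cdot x}h(x,0)\,dx.$$
Since $g(\zeta)<\nu$, inequality (2.2) follows. Theorem 2 is proved. ∎

Under the hypotheses of Corollary 3, inequality (3.5) gives $E_v\ge0$ for $|v|=\sigma_{\rm lin}$. So $\sigma\le\sigma_{\rm lin}$ by conclusion 3 of Theorem 1. The reverse inequality is conclusion 3 of Theorem 2. Corollary 3 is proved. ∎

## 8 A nonlinear inequality of Hardy type

The next lemma shows that the quadratic term is controlled by the linear operator with a small constant, even though the symbol of this operator may vanish on an ellipsoid. It relies on the exponential decay of the weighted function behind the front.

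**Lemma 8.1 (small amplitude is a small perturbation).** *Let $q>0$, $a>0$ and $\beta\in\mathbb R$, and write $x=(z,x')$. Let $\mathfrak m$ be the Fourier multiplier*
$$\mathfrak m(\eta)=\min\big(1,\ |a\eta_1^2+|\eta'|^2-\beta|\big).$$
*If $Y\in L^2(\mathbb R^n)$ satisfies $|Y|\le\delta e^{qz}$, then*
$$\|e^{-qz}Y^2\|\le C\delta\,\|\mathfrak mY\|.$$
*The constant $C$ does not depend on $\delta$ and is locally bounded in $(q,a,\beta)$.*

*Proof.* Let $\epsilon=aq^2/128$. Let $\chi(\eta')$ be a smooth cut-off, equal to $1$ where $|\eta'|^2\le\beta+\epsilon$ and to $0$ where $|\eta'|^2\ge\beta+2\epsilon$. Let $\omega^2=(\beta-|\eta'|^2)/a$ and
$$G(z,\eta')=\mathbf 1_{\{z>0\}}\frac{\sin\omega z}\omega.$$
On the support of $\chi$ we have $|\operatorname{Im}\omega|\le q/8$. So $G$, $G_z$ and each of their $\eta'$-derivatives are $O(e^{qz/4})$ there.

For an integer $R\ge1$, let $\theta_R(z)=\theta_0(z-R)$, where $\theta_0$ is smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,+\infty)$. Then, with $\delta_0$ the Dirac mass at $z=0$,
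$$(\partial_z^2+\omega^2)(\theta_RG)=\delta_0+2\theta_R'G_z+\theta_R''G.$$
Let $J_R$ be the kernel whose Fourier transform in $x'$ is $-\chi\,(2\theta_R'G_z+\theta_R''G)$. It is supported in $\{R\le z\le R+1\}$, and $\|J_R\|_{L^1}\le Ce^{qR/4}$. Hence
$$|J_R*Y|\le C_1\delta e^{qz-3qR/4}. \tag{8.1}$$

The full Fourier transform of $J_R$ satisfies
$$\chi-\widehat{J_R}=\chi\,(\omega^2-\eta_1^2)\,\widehat{\theta_RG}.$$
The left-hand side and $\chi\,\widehat{\theta_RG}$ are both $O(e^{qR/4})$, and $1-\chi\le C\mathfrak m$. Therefore $|1-\widehat{J_R}|\le Ce^{qR/4}\mathfrak m$, and
$$\|Y-J_R*Y\|\le Ce^{qR/4}\|\mathfrak mY\|. \tag{8.2}$$

Split $\{Y\ne0\}$ into sets $\Omega_R$, according to the least integer $R\ge1$ such that $|Y|>2C_1\delta e^{qz-3qR/4}$. On $\Omega_R$ we have
$$e^{-qz}|Y|\le C\delta e^{-3qR/4}\qquad\text{and, by (8.1),}\qquad|Y|\le2|Y-J_R*Y|.$$
By (8.2),
$$\|e^{-qz}Y^2\|_{L^2(\Omega_R)}\le C\delta e^{-qR/2}\|\mathfrak mY\|.$$
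Summing over $R$ completes the proof. ∎
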